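# A proof of the pointed sphere conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a quasisymmetric homeomorphism of the one-point compactification of a Carnot group moves the point at infinity, then the group is Euclidean or a Heisenberg group over $\mathbb C$, $\mathbb H$ or $\mathbb O$. Together with a theorem of Carrasco Piaggio, this proves Cornulier's pointed sphere conjecture.

## 1. Introduction

A *purely real Heintze group* is a semidirect product $G\rtimes\mathbb R$, where $G$ is simply connected and nilpotent and $\mathbb R$ acts through a derivation with positive real eigenvalues. It has a left-invariant metric of negative curvature, and its boundary is the sphere $\hat G=G\cup\{\infty\}$. It is *of Carnot type* if $G$ is a Carnot group and $\mathbb R$ acts by dilations.

Call $G$ an *Iwasawa group* if it is $\mathbb R^n$ or a Heisenberg group over $\mathbb C$, $\mathbb H$ or $\mathbb O$. The corresponding Heintze groups of Carnot type are the rank-one symmetric spaces. The *pointed sphere conjecture* [Co, Conjecture 19.104] asserts that for every other purely real Heintze group, all self-quasi-isometries fix $\infty$.

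**Previous results.** Pansu [P1] proved the conjecture for groups not of Carnot type with diagonalizable derivation. Carrasco Piaggio [CP] proved it for all groups not of Carnot type. In Carnot type, the known results cover the following situations.

- The graded automorphisms act reducibly on the first layer (Le Donne–Xie [LX], Le Donne–Pallier–Xie [LPX, Proposition 5.1]).
- The group is non-rigid, meaning that its smooth local contact maps form an infinite-dimensional family (Xie, and Kleiner–Müller–Xie; see [KMX]).
- Quasiconformal maps are known to be smooth, as for groups whose graded automorphisms are all conformal [CC] and for upper triangular groups [KMX2].

Freeman [F] and Cowling–Ottazzi [CO] treated $1$-quasiconformal maps of arbitrary Carnot groups. To our knowledge, the conjecture remained open for general rigid Carnot groups, whose quasiconformal maps are not known to be smooth.

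**Theorem A.** *Let $G$ be a Carnot group, and give $\hat G$ the sphericalized Carnot–Carathéodory metric. If a quasisymmetric homeomorphism of $\hat G$ moves $\infty$, then $G$ is an Iwasawa group.*

**Theorem B.** *The pointed sphere conjecture is true.*

Theorem B follows from [CP] and Theorem A, since quasi-isometries induce quasisymmetric boundary maps. Theorem A also proves the Carnot case of a conjecture of Freeman and Le Donne [FL, Conjecture 1.1]: only Iwasawa groups admit quasi-inversions. We neither use nor prove smoothness of general quasiconformal maps.

**Method.** As in [F], one inversion, together with the translations, generates a $2$-transitive group, so $\infty$ can be exchanged with an ordinary point. In the conformal case Freeman then applies the classification of locally compact $2$-transitive groups. In general local compactness is unavailable. We instead use the exchange to turn closed forms supported in half-spaces into closed forms with bounded support. Such forms can exist only under strong algebraic conditions. These force $G$ to be abelian, Heisenberg, or covered by the conformal case.

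The main analytic input is the approximation theorem of [KMX]. We use the standard structure theory of real reductive groups [Kn] freely.

## 2. The inversion and its structure group

Suppose, for a contradiction, that $G$ satisfies the hypothesis of Theorem A and is not an Iwasawa group.

### Forms

The Lie algebra $\mathfrak g$ is graded and generated by its part $V$ of *grade* one. The grading extends to $\Lambda\mathfrak g$, to polynomials on $G$, and to the enveloping algebra $U$, which acts by left-invariant differential operators. Let $\nu$ be the homogeneous dimension, $0$ the identity, and $|x|=d(0,x)$.

A form has grade $\ge w$ if it vanishes on multivectors of grade $<w$. We regard $\xi\in V^*$ both as a closed $1$-form and as a homomorphism $G\to\mathbb R$. For a Sobolev map $f$, the notation $f^*\omega$ means pullback by the Pansu differential $Df$.

**Approximation theorem** [KMX]. *Let $\Omega\subset G$ be open and $f\in W^{1,p}_{\rm loc}(\Omega,G)$ with $p>\nu$. There are smooth maps $f_\rho$, defined on open sets exhausting $\Omega$ and converging locally uniformly to $f$, whose ordinary pullbacks satisfy*
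$$\int f_\rho^*\omega\wedge\beta\longrightarrow\int f^*\omega\wedge\beta .$$
*This holds whenever $\omega$ and $\beta$ are smooth forms of complementary degrees and of grades $\ge w$ and $\ge\nu-w$, with $\beta$ compactly supported in $\Omega$.*

### The inversion

Conjugating a translation by the given map produces an orientation-preserving quasisymmetric map that moves $\infty$. Together with the translations it generates a $2$-transitive group. Choose $\iota$ in this group exchanging $0$ and $\infty$.

Let $L$ be the group of orientation-preserving graded automorphisms of $\mathfrak g$. On $G\setminus\{0\}$ the map $\iota$ is quasiconformal. Hence it lies in $W^{1,p}_{\rm loc}$ for some $p>\nu$ and preserves null sets. Moreover, $D\iota\in L$ almost everywhere, and $|D\iota|^\nu$ is comparable to the Jacobian [P2, HK]. Since $\iota^{-1}$ is Hölder on $\hat G$, we have $|\iota(x)|\le C|x|^{-C}$ near $0$. Therefore
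$$\int_{|x|>r}|D\iota|^\nu\le Cr^{-C}\qquad(0<r\le1).\tag{1}$$

The group $L$ acts irreducibly on $V$ (compare [LPX]). Indeed, suppose that $\xi\neq0$ annihilates a nonzero invariant subspace. Then $\xi\circ\iota$ is constant along almost every line with a fixed direction in that subspace. It tends to zero at infinity, so it vanishes identically, which is absurd.

Thus $L$ is reductive. By [Mo], there is an inner product on $V$ for which $L$ is closed under transposition. Extend it to $\mathfrak g$ by viewing each layer as an orthogonal quotient of a tensor power of $V$.

Write $L=KAN$ for an Iwasawa decomposition, with $K$ orthogonal and $\mathfrak a$ symmetric. The algebra $\mathfrak a$ contains the generator of the dilations. Put $N^-=N^T$, and let $F\subset K$ be the subgroup normalizing both $A$ and $N$. Then $L=L^0F$, and the Bruhat decomposition shows that $N^-AFN$ is dense in $L$.

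If $\dim\mathfrak a=1$, then $L$ consists of similarities, so $\iota$ is $1$-quasiconformal and smooth [CC]. This is the situation of [F]. It is impossible here, because conformal maps between domains of a non-Iwasawa Carnot group are affine [CO, Theorem 4.1]. **Hence $\dim\mathfrak a\ge2$.**

### The weight polytope

Let $\Pi$ be the convex hull of the $\mathfrak a$-weights of $V$. It has positive dimension. To a weight $\mu$ occurring in grade $j$ of $\mathfrak g$, associate the *point* $\mu/j\in\Pi$.

For a face $e$, the weight spaces with points in $e$ form a Carnot subalgebra $\mathfrak g_e$, with first layer $V_e$. The other weight spaces form an ideal. Thus $\mathfrak g_e$ is a retract of $\mathfrak g$, and we use the retraction to extend forms from $\mathfrak g_e$ to $\mathfrak g$.

The highest weights of the irreducible $L^0$-summands of $V$ are conjugate under $F$, so they have equal norms. They are therefore exactly the dominant vertices of $\Pi$, and all vertices are conjugate. Put
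$$m=\dim V_\lambda\qquad(\lambda\text{ a vertex}).$$

Call a face *dominant* if it is the set where some dominant $\tau\in\mathfrak a$ is maximal. Every face is conjugate to a dominant one under the Weyl group of $L^0$. For a dominant face, $V_e$ is generated from its dominant vertex spaces by the negative root spaces that commute with $\tau$. Consequently there are two kinds of dominant edges.

- A *root edge* is $[\lambda,s_\alpha\lambda]$, where $\lambda$ is dominant and $\alpha$ is a simple root with $\langle\lambda,\alpha\rangle>0$. Its weights in $V$ are $\lambda,\lambda-\alpha,\dots$.
- A *toral edge* has two dominant endpoints $\lambda,\lambda'$, and $V_e=V_\lambda\oplus V_{\lambda'}$.

The *compression* of a linear map to a subspace is its restriction followed by orthogonal projection. Let $L_e$ be the group of automorphisms of $\mathfrak g_e$ induced by elements of $L$ preserving both $\mathfrak g_e$ and $\mathfrak g_e^\perp$. For dominant $e$, the group $N$ preserves $\mathfrak g_e$ and $N^-$ preserves $\mathfrak g_e^\perp$. This gives:

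**(C)** *The compression of $n^-akn\in N^-AFN$ to $\mathfrak g_e$ lies in $L_e$ if $ke=e$. Otherwise it factors through $\mathfrak g_{e\cap ke}$. For a vertex, it is zero or a similarity.*

An *upper subalgebra* $\mathfrak h$ is the sum of the weight spaces on which some dominant $\tau\in\mathfrak a$ is positive. Dominant faces give upper subalgebras. So do initial segments of dominant edges starting at a dominant endpoint.

The volume forms of $\mathfrak h$ and $\mathfrak h^\perp$ are closed forms on $\mathfrak g$, because they have extreme $\tau$-weights and $d$ preserves both weight and grade. Since $L=KAN$ and $AN$ preserves $\mathfrak h$, Fubini's theorem gives:

**(N)** *Given $\mathfrak h$, we may replace $\iota$ by $k\iota$ for some $k\in K$ so that the compression of $D\iota$ to $\mathfrak h$ is invertible on a set of positive measure.*

## 3. Two obstructions

The first obstruction is a calibration argument.

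**Proposition 1.** *Let $\mathfrak h$ be an upper subalgebra with $0\ne\mathfrak h\cap V\ne V$. Then some element of $F$ preserves $\mathfrak h$ and reverses its orientation.*

*Proof.* Suppose not. Let $\theta,\theta'$ be the volume forms of $\mathfrak h,\mathfrak h^\perp$. Then $g^*\theta\wedge\theta'=\Delta(g)\,\theta\wedge\theta'$, where $\Delta(g)$ is the determinant of the compression of $g$ to $\mathfrak h$.

The number $\Delta(n^-akn)$ is a positive multiple of $\Delta(k)$. Since $k$ permutes weight spaces, $\Delta(k)=0$ unless $k\mathfrak h=\mathfrak h$. By density, $\Delta\ge0$ on $L$. By (N), we may assume that $\Delta(D\iota)>0$ on a set of positive measure.

Choose factors $\xi,\xi'\in V^*$ of $\theta,\theta'$. For suitable signs and some $\varepsilon>0$, a subset of positive measure also satisfies $\xi\circ\iota>\varepsilon$ and $\xi'>\varepsilon$. Let $u\geq 0$ be smooth and positive exactly on $(\varepsilon,\infty)$. The forms $\omega=u(\xi)\theta$ and $\beta=u(\xi')\theta'$ are closed, and $\int\iota^*\omega\wedge\beta>0$.

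By the Poincaré lemma on $G$ and on a half-space, $\beta=d\gamma$ with $\gamma=0$ on $\{\xi'<\varepsilon/2\}$. Choose $\chi\in C_c^\infty(G)$ equal to $1$ near the bounded set $\iota^{-1}\{\xi\ge\varepsilon/2\}$. Then $\chi\gamma$ has compact support in $G\setminus\{0\}$. For the approximations $f_\rho$ of $\iota$, the form $f_\rho^*\omega$ eventually vanishes on the support of $d\chi\wedge\gamma$. Stokes' theorem gives $\int f_\rho^*\omega\wedge\chi\beta=0$. In the limit $\int\iota^*\omega\wedge\beta=0$, a contradiction. ∎

For the second obstruction, let $C_k=U\otimes\Lambda^k\mathfrak g$ be the Chevalley–Eilenberg resolution, with boundary $\partial$. A $k$-form is a $U$-linear map from $C_k$ to functions, and $d\omega=\omega\circ\partial$. Let $C_k^{\le w}$ and $C_k^{<w}$ be the submodules generated by the $k$-vectors of the indicated grades.

Let $E\ne0$ be a space of closed left-invariant $k$-forms of pure grade $w\ge1$. Write $E^\perp$ for its annihilator among the $k$-vectors of grade $w$, and define
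$$M_E=C_k^{\le w}\big/\big(C_k^{<w}+U\otimes E^\perp+(\partial C_{k+1}\cap C_k^{\le w})\big).$$
This graded module is generated by $E^*$, that is, by the classes $[z]$ of $k$-vectors of grade $w$. If $z'$ is a Lie algebra $(k+1)$-cycle of grade $w+1$, and $(X_j)$ is an orthonormal basis of $V$, then $\partial(1\otimes z')$ gives the relation
$$\sum_jX_j\,[\,i_{X_j}z'\,]=0.\tag{2}$$
Here $i$ denotes contraction. An $E$-valued distribution is a *solution* if it satisfies all the relations of $M_E$.

**Lemma 2.** *Let $E$ be $L$-invariant. If $\omega$ is a smooth closed form of grade $\ge w$ whose grade-$w$ part is $E$-valued, then the grade-$w$ part of $\iota^*\omega$ is a solution on $G\setminus\{0\}$.*

*Proof.* That part is $E$-valued because $D\iota\in L$. Take $c\in C_{k+1}$ with $\partial c\in C_k^{\le w}$, and take $\psi\in C_c^\infty(G\setminus\{0\})$. Integration by parts gives a test form $\beta$ with $\int\Theta\wedge\beta=\int\psi\,\Theta(c)$ for all $(k+1)$-forms $\Theta$. Then
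$$\int\Theta'\wedge d\beta=\pm\int\psi\,\Theta'(\partial c)$$
for all $k$-forms $\Theta'$. In particular, $d\beta$ has grade $\ge\nu-w$. The approximation theorem and Stokes' theorem give $\int\iota^*\omega\wedge d\beta=0$, as required. ∎

The ring $U$ is a Noetherian domain, so it has a skew field of fractions. We may therefore speak of ranks and torsion submodules. If $E$ is $L$-invariant, then $L$ acts semilinearly on $M_E$ and preserves its torsion submodule.

**Proposition 3.** *Let $E$ be $L$-invariant. Then $M_E$ is not a torsion module in either of the following cases:*

*(a) $\xi\wedge\theta=0$ for some nonzero $\xi\in V^*$ and $\theta\in E$;*

*(b) the vertex algebras $\mathfrak g_\lambda$ are abelian.*

*Proof.* Suppose that $M_E$ is torsion. We claim that there are no nonzero $\xi\in V^*$ and $\theta\in E$ such that $\xi^n\theta$ is a solution for every $n\ge0$. This settles (a), since in that case these forms are closed.

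Suppose such $\xi,\theta$ exist. The module of polynomials on $G$ is the graded dual of $U$ under the pairing $(D,P)\mapsto(DP)(0)$, so it is injective among graded modules. Hence the homomorphism on $M_E$ defined by $\xi^n\theta$ extends to
$$C_k/(C_k^{<w}+U\otimes E^\perp+\partial C_{k+1}).$$
In other words, $\xi^n\theta$ is the grade-$w$ part of a closed form of grade $\ge w$.

By Lemma 2 and Weierstrass approximation, $u(\xi\circ\iota)\,\iota^*\theta$ is a solution for every continuous $u$. Take $u$ bounded, zero on $(-\infty,1]$ and positive elsewhere. Since $\iota(\infty)=0$, we obtain a nonzero solution with bounded support.

Let $\varphi$ be one of its components. As $M_E$ is torsion, $D\varphi=0$ for some nonzero homogeneous $D\in U$. By (1), $\varphi$ extends across $0$ to a compactly supported distribution $\tilde\varphi$: subtract a Taylor polynomial of high order from the test function. Then $D\tilde\varphi$ is supported at $0$, so it annihilates all homogeneous polynomials of large grade.

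The formal transpose $D^t$ is surjective on polynomials, since the dual map is right multiplication by $D^t$ in the domain $U$. Thus $\tilde\varphi$ also annihilates all homogeneous polynomials of large grade. It therefore has the same moments as some distribution supported at $0$, and so equals that distribution. Hence $\varphi=0$. This contradiction proves the claim.

For (b), choose $\tau\in\mathfrak a$ vanishing at the vertex $\lambda$ and negative on the rest of $\Pi$. Let $M'$ be the eigenspace of the largest $\tau$-eigenvalue in $M_E$. It is a graded module over the polynomial ring $U(\mathfrak g_\lambda)=\operatorname{Sym}V_\lambda$, generated in grade $w$. It is also a quotient of $M_E$.

If the support of $M'$ contained a real point $\xi\ne0$, there would be a nonzero homomorphism from $M_E$ to the character $\xi$ of $U$. Its values on generators would define $\theta\in E$. By homogeneity of the relations, every $\xi^n\theta$ would be a solution, contrary to the claim.

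So $M'$ is annihilated by a homogeneous elliptic polynomial $P\in\operatorname{Sym}V_\lambda$. Take $0\ne[z]\in M'$ and $\theta\in E$. On almost every left coset of $\exp V_\lambda$, the function $(\iota^*\theta)(z)$ is killed by $P$ and lies in $L^{\nu/w}$, by (1). Its Fourier transform is supported at the origin, so it vanishes. This cannot hold for every $\theta$, because $D\iota$ acts invertibly on $E$. ∎

## 4. Vertices and edges

**Proposition 4.**

*(i) The vertex algebras are abelian.*

*(ii) If there is a toral edge, then $m=1$.*

*(iii) If $m=1$ and $e=[\lambda,s_\alpha\lambda]$ is a root edge with $\dim V_e>2$, then $[V_\lambda,V_{\lambda-\alpha}]=0$.*

*Proof.* Fix a dominant edge $e$ and a dominant endpoint $\lambda$. Let $\lambda'$ be the next weight of $V$ along $e$. Let $\mathfrak h$ be the upper subalgebra with points in $[\lambda,\lambda')$, let $z$ be its unit top multivector, and let $\mu$ be the weight of $z$.

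Let $E$ be spanned by the $L$-translates of the volume form of $\mathfrak h$. By Proposition 3(a), $M_E$ is not torsion. Orthogonal projection identifies $E^*$ with
$$\operatorname{span}(Lz)=\sum_{k\in F}U(\mathfrak n^-)\,kz.\tag{3}$$

Let $X_1,\dots,X_m$ be an orthonormal basis of $V_\lambda$. For $Y\in V_{\lambda'}$, the space $\mathfrak h+\mathbb RY$ is a nilpotent subalgebra, so $Y\wedge z$ is a cycle. By (2),
$$Y[z]=\sum_iX_i\,[Y\wedge i_{X_i}z].\tag{4}$$
The multivectors on the right lie in $\Lambda\mathfrak g_e$ and have weight $\mu-\lambda+\lambda'$. Only those $k$ with $k\mathfrak h\subset\mathfrak g_e$ contribute to this weight in (3). For such $k$, the vertex $k\lambda$ is a dominant endpoint of $e$. If $k\lambda=\lambda$, then $kz=\pm z$.

**Step 1: toral edges.** Here the only possible weights of (3) in $\Lambda\mathfrak g_e$ are $\mu$ and $\mu-\nu_\lambda(\lambda-\lambda')$, where $\nu_\lambda$ is the homogeneous dimension of $\mathfrak g_\lambda$. If $\nu_\lambda>1$, then (4) reads $Y[z]=0$, and $M_E$ is torsion. Hence $\nu_\lambda=m=1$. This proves (ii), and (i) in this case.

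**Step 2: an equation for root edges.** Now $\lambda'=\lambda-\alpha$. Put $\mathfrak u=\mathfrak l_{-\alpha}$. For $Z\in\mathfrak u$, the element $[Z^T,Z]$ is $|Z|^2$ times a fixed element of $\mathfrak a$. Since $Z^T$ kills $V_\lambda$ and $z$, we can scale the norm on $\mathfrak u$ so that
$$|ZX|=|Z||X|\quad(X\in V_\lambda),\qquad |Zz|^2=c|Z|^2 .$$
Here $c\ge m$, because $|Zz|^2\ge\sum_i|ZX_i|^2$.

Define $T_X:\mathfrak u\to V_{\lambda'}$ by $T_XZ=ZX$, and put $T_i=T_{X_i}$. Then $T_i^*T_j+T_j^*T_i=2\delta_{ij}$. The $(\mu-\alpha)$-weight space of (3) is $\mathfrak uz$, and $\langle Zz,Y\wedge i_{X_i}z\rangle=\langle T_iZ,Y\rangle$. So (4) becomes
$$cY[z]=\sum_iX_i\,[(T_i^*Y)z].\tag{5}$$

Since $M_E$ is not torsion, there is a nonzero $U$-linear map $\Phi:M_E\to U$. Put $s(g)=\Phi[gz]$ for $g\in L$. Identify $U$ with the polynomials on $\mathfrak g^*$ by symmetrization. Left multiplication by $X\in\mathfrak g$ then takes the form
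$$P\longmapsto XP+\tfrac12\{X,P\}+\text{terms of lower degree},$$
where $\{\,,\}$ is the Lie–Poisson bracket and degree means ordinary polynomial degree. Let $\sigma_0(g)$ be the homogeneous component of $s(g)$ of the highest degree that occurs for any $g$, and let $\sigma_1(g)$ be the component of degree one less. After conjugating $\Phi$ by an element of $L$, we may assume $\sigma_0(1)\ne0$.

We work with functions of $(g,\ell)\in L^0\times\mathfrak g_{\mathbb C}^*$. Let $\nabla_Z$ be differentiation along $ge^{tZ}$, and let $\nabla$ be the resulting $\mathfrak u_{\mathbb C}$-valued gradient. Set
$$x_i=\ell(gX_i),\qquad \langle y,Y\rangle=\ell(gY)\quad(Y\in V_{\lambda'}),\qquad T_x=\sum_i x_iT_i .$$
Apply $g$ and then $\Phi$ to (5). The two highest degrees give
$$T_x\nabla\sigma_0=c\sigma_0y,\qquad T_x\nabla\sigma_1+\tfrac12\sum_iT_i\{x_i,\nabla\sigma_0\}=c\sigma_1y+\tfrac c2\{y,\sigma_0\}.$$
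At $g=1$ the coordinates $x$ and $y$ are independent. The first equation therefore forces $T_x$ to be generically onto. So each $T_i$ is an orthogonal isomorphism.

Put
$$v=\tfrac12\log\sum_i x_i^2,\qquad q=\nabla v=\frac{T_x^*y}{\sum_i x_i^2}=T_x^{-1}y .$$
The first equation says $\nabla\log\sigma_0=cq$. Substituting this and $y=T_xq$ in the second gives
$$\tfrac2c\,\nabla(\sigma_1/\sigma_0)=\{q,\log\sigma_0\}-T_x^{-1}\sum_iT_i\{x_i,q\}.$$
Thus the *rational* function $h=\frac2c\,\sigma_1/\sigma_0-\{v,\log\sigma_0\}$ satisfies
$$\nabla h=c\{q,v\}-T_x^{-1}\sum_iT_i\{x_i,q\}.\tag{6}$$

**Step 3: $m\le2$.** Fix $0\neq Z\in\mathfrak u$ and restrict to $g=e^{tZ}$. For generic $\ell$, the function $\nabla_Zh$ is the derivative of a rational function of $t$, so it has no residues. Replacing $\ell$ by $\ell\circ e^{t_0Z}$ moves a pole from $t_0$ to $0$.

Suppose $m=1$ and write $X=X_1$. Equation (6) reads
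$$\nabla_Zh=(c+1)\,\ell(g[ZX,X])/\ell(gX)^2.$$
The vanishing of the residue gives
$$\ell([Z^2X,X])\,\ell(ZX)=\ell([ZX,X])\,\ell(Z^2X)\quad\text{whenever }\ell(X)=0.$$
The vectors involved have distinct weights, so $[ZX,X]=0$ or $Z^2X=0$. In the second case $\mathfrak{sl}_2$-theory gives $s_\alpha\lambda=\lambda-\alpha$, whence $\dim V_e=2$. This proves (iii).

Suppose $m=2$. Put $a=x_1+ix_2$ and $b=x_1-ix_2$. The Clifford relations give $(T_1+iT_2)\nabla a=0=(T_1-iT_2)\nabla b$. Hence (6) becomes
$$\nabla\Big(h-\frac c4\{\log a,\log b\}\Big)=\frac{c+2}4\Big(\frac{\{\nabla a,a\}}{a^2}+\frac{\{\nabla b,b\}}{b^2}\Big)+\frac c{2a}\Big\{\frac{\nabla b}b,a\Big\}.$$
The residue at $a=0$ is a polynomial in $1/b$, and $b$ is a free coordinate. Its $b^{-2}$ coefficient is $\frac c2\{a,b\}\nabla_Zb/\nabla_Za$. So $[X_1,X_2]=0$, which proves (i) in this case.

**Step 4: $m\ge3$.** Differentiate (6) at $g=1$. Choose $\ell$ with $x=(1,0,\dots,0)$ and $y=0$, vanishing on the weight spaces $2\lambda$ and $2\lambda-\alpha$. At this point all $\{x_i,x_j\}$ and $\{x_i,y\}$ vanish, so $\nabla_Z\{x_i,q\}=T_1^*\nabla_Z\{x_i,y\}$. Using $T_1T_i^*T_1=-T_i$ for $i\ne1$, we find that the $Z$-derivative of the $Z'$-component of the right side of (6) is
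$$-(c+2)\,\ell\big(Z[X_1,Z'X_1]\big)+\sum_i\ell\big(Z[X_i,Z'X_i]\big).\tag{7}$$

Let $\sum_r Z_r\wedge Z_r'\in\Lambda^2\mathfrak u$ satisfy $\sum_r[Z_r,Z_r']=0$. Then $\sum_r[\nabla_{Z_r},\nabla_{Z'_r}]h=0$. The resulting identity for the right side of (6) extends by continuity to our chosen point. Put $Q(X)=\sum_r[Z_rX,Z_r'X]$. Since $\ell$ is arbitrary on the weight space $2\lambda-2\alpha$, (7) gives
$$(c+2)Q(X_1)=\sum_iQ(X_i).$$
This holds for every orthonormal basis. As $c+2>m$, summing over the choice of first vector shows that $Q=0$.

Fix unit vectors $X\in V_\lambda$ and $Z_0\in\mathfrak u$. Define an isometric embedding $j:V_\lambda\to\mathfrak u$ by $jX'=T_X^*Z_0X'$, so that $Z_0^TZX=j^*Z$. Applying $Z_0^T$ twice to $Q(X)=0$ gives
$$\sum_r[j^*Z_r,j^*Z_r']=0.$$
Let $W\subset\Lambda^2V_\lambda$ be the orthogonal complement of the kernel of the bracket. We have shown that $jW$ is orthogonal to the kernel of the bracket on $\Lambda^2\mathfrak u$.

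The algebra $\mathfrak l_{-\alpha}\oplus\mathfrak l_{-2\alpha}$ is a rank-one Iwasawa algebra, hence of Heisenberg type [CDKR]. This means that every element of $\Lambda^2\mathfrak u$ orthogonal to that kernel is a multiple of an orthogonal complex structure.

Suppose $W\ne0$. Then $j$ is onto, and $W$ consists of multiples of orthogonal complex structures. Hurwitz's theorem, applied to $(Z,X)\mapsto ZX$, gives $m=4$ or $m=8$.

If $m=8$, the operators $[Z^T,Z']|_{V_\lambda}=Z^TZ'|_{V_\lambda}$ with $Z\perp Z'$ form a spin representation of $\mathfrak{so}(8)$. They therefore span $\mathfrak{so}(V_\lambda)$. They preserve $W$, so $W=\Lambda^2V_\lambda$. This is impossible, since that space contains degenerate elements.

If $m=4$, orient $V_\lambda$ so that $W\subset\Lambda^-$. The bracket then kills $\Lambda^+$. Thus, for $0\ne J\in\Lambda^+$, the form $\theta=i_J\mathrm{vol}_{\mathfrak g_\lambda}$ is closed. By (C), the restriction of $\iota^*\theta$ to $\mathfrak g_\lambda$ is $i_R\mathrm{vol}_{\mathfrak g_\lambda}$ for a $\Lambda^+$-valued function $R$. By (N), we may assume $R\not\equiv0$.

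Apply Lemma 2 to the span of $L\theta$. Use (2) for the top multivectors of the codimension-one ideals of $\mathfrak g_\lambda$. We get $\sum_iX_iR_{il}=0$ for every $l$.

Write $R=\sum_a t_aJ_a$ in a quaternionic basis of $\Lambda^+$, and let $\mathbf X$ be the column of vector fields $X_i$. Then $\sum_aJ_a\mathbf Xt_a=0$. Also $\mathbf X^TJ_a\mathbf X=0$, because the bracket kills $J_a$. Applying $\mathbf X^TJ_b$ gives $\sum_iX_i^2t_b=0$.

By (1), on almost every left coset of $\exp\mathfrak g_\lambda$ the function $t_b$ is therefore a harmonic function in $L^p$, where $p=\nu/(\nu_\lambda-2)$. The mean value inequality for the sub-Laplacian forces $t_b=0$, a contradiction. Hence $W=0$, which completes (i). ∎

By Propositions 3(b) and 4(i), **no nonzero $L$-invariant space $E$ has a torsion module $M_E$.**

## 5. Relations

Write $\mathfrak g=\mathfrak f/\mathfrak r$, where $\mathfrak f$ is the free Lie algebra on $V$, and denote the quotient map by $a\mapsto\bar a$. The Fox derivative $\delta:\mathfrak f\to U\otimes V$ is defined by
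$$\delta X=1\otimes X,\qquad\delta[a,b]=\bar a\,\delta b-\bar b\,\delta a.$$
Call a subspace $S$ of the lowest nonzero grade of $\mathfrak r$ *full* if $U\delta S$ has rank at least $\dim V-1$.

**Proposition 5.** *Every $L$-invariant full subspace generates the ideal $\mathfrak r$. The same holds for $\mathfrak g_e$ and $L_e$ when $e$ is a dominant edge with $\dim V_e=2$.*

*Proof.* Suppose that the ideal $(S)$ first differs from $\mathfrak r$ in grade $w$. Hopf's formula gives $H^2(\mathfrak g)=(\mathfrak r/[\mathfrak f,\mathfrak r])^*$. Let $E$ consist of the closed $2$-forms of grade $w$ that are orthogonal to the exact forms and whose classes annihilate $(S)$. Then $E$ is nonzero and invariant. We show that $M_E$ is torsion.

By exactness of the resolution,
$$M_E\cong\partial C_2^{\le w}/P,\qquad P=\partial(C_2^{<w}+U\otimes E^\perp).$$
The numerator lies in the kernel of $U\otimes\mathfrak g_{\le w}\to U$, which has rank $\dim\mathfrak g_{\le w}-1$. It suffices to show that $P$ has this rank.

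Each $Y\in\mathfrak g$ of grade between $2$ and $w$ is the bracket of a bivector orthogonal to the cycles. The boundary of that bivector lies in $P$. It equals $-1\otimes Y$ plus terms whose second factor has lower grade. These boundaries give $\dim\mathfrak g_{\le w}-\dim V$ elements of $P$ that are independent modulo $U\otimes V$.

By induction, $\delta a\equiv1\otimes\bar a$ modulo $\partial C_2^{\le j}$ for $a$ of grade $j$. Hence a relation $\sum[a,b]\in S$ of grade $j$ has Fox derivative congruent to $\partial(1\otimes\sum\bar a\wedge\bar b)$ modulo $\partial C_2^{<j}$. The cycle $\sum\bar a\wedge\bar b$ represents that relation, so it lies in $E^\perp$ if $j=w$. Thus $\delta S\subset P$, and fullness supplies the remaining rank $\dim V-1$. So $M_E$ is torsion, a contradiction.

For the edge, the same construction gives an $L_e$-invariant space $E_0$ of $2$-forms on $\mathfrak g_e$ whose module over $U(\mathfrak g_e)$ is torsion. Let $E$ be the span of its $L$-translates. The vertex algebras are lines, so (C) shows that $E$ restricts to $E_0$ on $\mathfrak g_e$. Inclusion of chains therefore induces a map $M_{E_0}\to M_E$. The $L$-translates of its image generate $M_E$, which is again torsion. ∎

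We use the following standard fact [Ka].

**(KM)** *The Lie algebra defined by the Serre relations $(\operatorname{ad}f_i)^{1-a_{ij}}f_j=0$ of a generalized Cartan matrix is finite-dimensional only if the matrix has finite type. In that case it is the nilradical of a Borel subalgebra of the corresponding semisimple Lie algebra.*

**Proposition 6.** *If $e$ is a dominant edge with $\dim V_e=2$, then $\mathfrak g_e$ is abelian.*

*Proof.* Let $X,Y$ span the two vertex spaces, with $X$ at a dominant vertex. Let $S$ be an irreducible $L_e$-submodule of the relations of lowest grade $w$. A nonzero relation of lowest grade has nonzero Fox derivative, since $U(\mathfrak g_e)$ agrees with the tensor algebra below grade $w$. So $S$ is full, and it generates all relations.

For large $n$, the elements $(\operatorname{ad}X)^nY$ and $(\operatorname{ad}Y)^nX$ are relations. Comparing bidegrees shows that $S$ contains $(\operatorname{ad}X)^{w-1}Y$ and $(\operatorname{ad}Y)^{w-1}X$.

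For a toral edge, these two elements span $S$, and (KM) gives $w\le3$. For a root edge, $S$ is the $\mathfrak{sl}_2$-module they generate. Writing $Y=ZX$, the algebra $\mathbb RZ\ltimes\mathfrak g_e$ has defining relations $(\operatorname{ad}X)^wZ=(\operatorname{ad}Z)^2X=0$, so $w\le4$. Thus a nonabelian $\mathfrak g_e$ is free nilpotent of step two or three.

In step two, $e\ne\Pi$ because $G$ is not Heisenberg. Every graded automorphism of $\mathfrak g_e$ preserves its orientation. This contradicts Proposition 1.

In step three, take the upper subalgebra
$$\mathfrak h=\operatorname{span}\{X,\,[X,[X,Y]],\,[X,Y]\}.$$
An element of $F$ preserving $\mathfrak h$ acts on $X$ and $Y$ by signs. The top multivector of $\mathfrak h$ has bidegree $(4,2)$, so it is fixed. This again contradicts Proposition 1. ∎

Let $\mathcal L\subset GL(V_{\mathbb C})$ be the connected reductive group with Lie algebra $\mathfrak l_{\mathbb C}$. Fix a Borel subgroup $B$ containing $AN$.

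**Lemma 7.** *Let $X\in V_{\mathbb C}$ be a $B$-eigenvector, and let $Y$ be linearly independent of $X$. For generic $\eta\in V^*_{\mathbb C}$, the following holds. If $\eta\wedge\eta'$ annihilates $\mathcal L(X\wedge Y)$, then $\eta'$ is a multiple of $\eta$ on the span of $\mathcal LX\cup\mathcal LY$.*

*Proof.* By counting dimensions in $\mathcal L\times V_{\mathbb C}^*$, the set $\{g:\eta(gX)=\eta(gY)=0\}$ has codimension at least two for generic $\eta$. The function
$$\eta'(gX)/\eta(gX)=\eta'(gY)/\eta(gY)$$
is regular off that set, hence everywhere. It descends to the projective variety $\mathcal L/B$, so it is constant. ∎

This lemma will be used with the following criterion. A nonzero space of relations $S\subset\Lambda^2V$ is full if, for some $\eta\in V_{\mathbb C}^*$, the condition $\eta\wedge\eta'\perp S$ implies $\eta'\in\mathbb C\eta$.

Indeed, $\delta S$ then has rank $\dim V-1$ after evaluation at the character $\eta$ of $U_{\mathbb C}$. Rows that are independent after this evaluation are independent over $U_{\mathbb C}$. To see this, note that the powers of the kernel of $\eta$ intersect in zero, and take the lowest nonzero term of a putative dependence in that filtration.

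## 6. Proof of Theorem A

### Case 1: $V_{\mathbb C}$ is reducible under $\mathcal L$

Decompose $V_{\mathbb C}=\bigoplus W_a$ into irreducibles, with highest vectors $X_a$. Each $X_a$ lies over a dominant vertex $\lambda_a$. Join $a\ne b$ if $\lambda_a=\lambda_b$ or if $[\lambda_a,\lambda_b]$ is a toral edge. This graph is connected, because the edge graph of $\Pi$ is connected and root edges stay within Weyl orbits.

The elements $X_a\wedge X_b$ for joined pairs are relations, by Propositions 4 and 6. Let $S_{\mathbb C}$ be the $\mathcal L$-module they generate. Equivalently, it is generated by the exterior squares of the spaces spanned by the highest vectors over each dominant vertex or toral edge. This description shows that $S_{\mathbb C}$ is invariant under $F$ and complex conjugation: they permute these faces and change $B$ only by conjugation in the centralizer of $\mathfrak a$. So $S_{\mathbb C}$ is the complexification of an $L$-invariant space $S$.

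Lemma 7 and connectedness show that $S$ is full. By Proposition 5, it generates all relations.

Projection onto any $W_a$ kills $S_{\mathbb C}$. Hence $\mathfrak g_{\mathbb C}$ maps onto the free Lie algebra on $W_a$, which forces $\dim W_a=1$. Projection onto $W_a\oplus W_b$ shows in the same way that every pair is joined. So $\mathfrak g$ is abelian, a contradiction.

### Case 2: $V_{\mathbb C}$ is irreducible under $\mathcal L$

Let $X$ be a highest vector, of weight $\Lambda$. Let $f_j$ be the negative simple root vectors of $\mathfrak l_{\mathbb C}$, and put $I=\{j:f_jX\ne0\}$. There is only one dominant vertex $\lambda$.

Some $i\in I$ satisfies $[X,f_iX]=0$. If $m\ge2$, choose $i$ with $f_iX\in V_\lambda\otimes\mathbb C$ and use Proposition 4(i). If $m=1$, every $f_iX$ with $i\in I$ lies over the second weight of a root edge, and Proposition 4(iii) or Proposition 6 applies.

The group $F$ and complex conjugation induce automorphisms of the Dynkin diagram of $\mathfrak l_{\mathbb C}$ that fix $\Lambda$. The highest vectors $X\wedge f_jX$, for $j$ in the orbit of $i$, generate the complexification of an $L$-invariant space $S$ of relations. It is full by Lemma 7, so it generates $\mathfrak r$.

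For every $j\in I$, the element $(\operatorname{ad}X)^nf_jX$ is a relation for large $n$. It can lie in $(S_{\mathbb C})$ only if the weight $2\Lambda-\alpha_j$ occurs in $S_{\mathbb C}$. Hence $I$ is a single orbit.

Put $f_0=X$. The semidirect product of $\mathfrak g_{\mathbb C}$ with the algebra generated by the $f_j$ now has the following defining relations:

- the Serre relations among the $f_j$, $j\ne0$;
- the relations $(\operatorname{ad}f_j)^{\Lambda(\alpha_j^\vee)+1}f_0=0$, which define the module $V_{\mathbb C}$;
- the relations $(\operatorname{ad}f_0)^2f_j=0$ for $j\in I$, which generate $S_{\mathbb C}$.

These are the Serre relations of a generalized Cartan matrix. It is indecomposable, because $\mathfrak l$ acts faithfully on $V$. By (KM), $\mathfrak g_{\mathbb C}$ is the nilradical of the maximal parabolic subalgebra attached to node $0$ in a simple Lie algebra.

The root at node $0$ is no shorter than its neighbours, and the diagram automorphisms fixing it permute those neighbours transitively. If it is not an end node, it is therefore the middle node of $A_{2k-1}$ or the central node of $D_4$. These give an abelian algebra and a Heisenberg algebra, respectively. The permitted end nodes also give abelian or Heisenberg algebras, with four exceptions. In Bourbaki's numbering they are
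$$(E_7,\alpha_2),\qquad(E_8,\alpha_2),\qquad(E_8,\alpha_1),\qquad(F_4,\alpha_4).$$
Real forms of abelian and Heisenberg algebras are again abelian and Heisenberg, so only these four cases remain.

**The three cases of type $E$.** The marked node is the first node of a subdiagram $D_n$. This is $\{2,3,4,5\}$ in the first two cases and $\{1,2,3,4,5\}$ in the third. The root spaces of $\mathfrak g_{\mathbb C}$ supported on it form an abelian retract $\mathfrak v\subset V_{\mathbb C}$, which is the standard module of $\mathfrak{so}(2n-2)$.

Let $E_+\subset\Lambda^{n-1}\mathfrak v^*$ be the space of self-dual forms. It generates an irreducible $\mathcal L$-module $E_{\mathbb C}$ of closed forms, whose restriction to $\mathfrak v$ is $E_+$. This module has multiplicity one in $\Lambda^{n-1}V^*_{\mathbb C}$, since its extreme weight does. The diagrams $E_7$ and $E_8$ have no nontrivial automorphisms, so $F$ and complex conjugation preserve its isomorphism class. Thus it is the complexification of an $L$-invariant space $E$.

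For non-null $\eta\in\mathfrak v^*$, wedging with $\eta$ is injective on $E_+$. Indeed, for a self-dual form, $\eta\wedge\theta=0$ implies $i_\eta\theta=0$, and hence $\langle\eta,\eta\rangle\theta=0$. So the relations (2) coming from $\Lambda^n\mathfrak v$ make $E_+^*$ torsion in $M_E\otimes\mathbb C$. Its $L$-translates generate that module. Hence $M_E$ is torsion, contradicting Proposition 3.

**The case $(F_4,\alpha_4)$.** Here $V$ is a real spin representation of a real form of $\mathfrak{so}(7,\mathbb C)$. That real form is $\mathfrak{so}(7)$ or $\mathfrak{so}(4,3)$. Since $\dim\mathfrak a\ge2$, it is the split form $\mathfrak{so}(4,3)$.

The weight spaces of $\mathfrak g$ are then lines, indexed by the positive roots $(a,b,c,d)$ of $F_4$ with $d>0$. The diagram $B_3$ has no nontrivial automorphisms. So an element of $F$ acts on these lines by $\epsilon_1^a\epsilon_2^b\epsilon_3^c\epsilon_4^d$, for some signs $\epsilon_i$. The fifteen roots sum to $(11,22,33,22)$. Since $F$ preserves the orientation of $\mathfrak g$, we have $\epsilon_1\epsilon_3=1$.

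The inequality $\frac23d-b>0$ defines an upper subalgebra $\mathfrak h$, with roots
$$(0,0,0,1),\quad(0,0,1,1),\quad(0,1,2,2),\quad(1,1,2,2).$$
Their sum is $(1,2,5,6)$. Thus every element of $F$ acts on $\mathfrak h$ with determinant $\epsilon_1\epsilon_3=1$. This contradicts Proposition 1.

All cases are excluded, which proves Theorem A and hence Theorem B. ∎
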